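\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Sym}{\mathop{\mathrm{Sym}}}
\newcommand{\Alt}{\mathop{\mathrm{Alt}}}
\newcommand{\sd}{\mathop{\mathrm{sd}}}

\begin{document}

\title[Non-evasive hypergraph properties]{The evasiveness conjecture fails for uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large $k$, we construct a non-trivial monotone property of $k$-uniform hypergraphs on $2k$ vertices that is not evasive. This disproves the hypergraph version of the Aanderaa--Karp--Rosenberg conjecture.
\end{abstract}

\maketitle

\section{Introduction}

A \textit{property} of $k$-uniform hypergraphs on $n$ vertices is a family of such hypergraphs closed under isomorphism. It is \textit{monotone} if it is preserved by adding edges, and \textit{non-trivial} if some hypergraph has it and some hypergraph does not. We try to decide whether an unknown hypergraph has the property by asking, adaptively, whether given $k$-sets are edges. The property is \textit{evasive} if every strategy needs all $\binom nk$ questions in the worst case. The same terminology applies to any Boolean function.

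The Aanderaa--Karp--Rosenberg conjecture asserts that all non-trivial monotone graph properties are evasive. Kahn, Saks and Sturtevant~\cite{KSS} proved this when $n$ is a prime power, and Yao~\cite{Yao} proved the bipartite analogue; see~\cite{Sun} for a recent account. The monotone form of a conjecture of Rivest and Vuillemin~\cite{RV} predicts the same for every non-constant monotone Boolean function with a transitive symmetry group, and in particular for properties of uniform hypergraphs. In support of this, Kulkarni, Qiao and Sun~\cite{KQS} for $k=3$, and Black~\cite{Black} for every fixed $k$, showed that a positive proportion of the $k$-sets must be examined. We show that the prediction for hypergraphs is false.

\begin{theorem}\label{main}
For every sufficiently large $k$, there is a non-trivial monotone property of $k$-uniform hypergraphs on $2k$ vertices that is not evasive.
\end{theorem}

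In particular, the conjecture for transitive groups fails for a natural action of the symmetric group. Our proof needs $k$ to grow with $n$. It decides neither the case of graphs nor that of fixed $k$ and large $n$.

A non-evasive monotone function gives rise to a contractible simplicial complex~\cite{KSS}. Oliver found a vertex-transitive acyclic complex other than a simplex (see~\cite{KSS}), and Lutz~\cite{Lutz} found contractible ones. These examples come from the fixed-point-free action of $\Alt(5)$ discovered by Floyd and Richardson~\cite{FR}, and so does ours.

When $n=2k$, the $k$-sets come in complementary pairs. Our property requires the hypergraph to contain a member of each pair, and a member of each set in a certain invariant family of \textit{clauses}. The clauses are obtained by placing a contractible $\Sym(n)$-complex at random in the cube whose coordinates are the pairs. There is room for this because groups without large alternating sections have only small orbits on $k$-sets. We then delete from the clauses a few randomly chosen $k$-sets, and these are the ones that the strategy examines first. The Classification of the Finite Simple Groups is used in Sections~\ref{basic} and~\ref{estimates}.

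\subsection{Notation}
Throughout, $n=2k$ is large and $G=\Sym(n)$ acts on the left. We write $\Omega$ for the set of $k$-subsets of $\{1,\ldots,n\}$, $N=|\Omega|$, $\overline T$ for the complement of $T$, and $\mathcal P$ for the set of pairs $\{T,\overline T\}$. A pair \textit{separates} two points if $T$ contains exactly one of them.

A quantity is \textit{small} if it is at most $\exp((\log n)^{O(1)})$, and \textit{moderate} if its logarithm is small. All implied constants are absolute.

We write $\Delta(X)$ for the order complex of a poset $X$, and $\sd L$ for the barycentric subdivision of $L$. Simplicial complexes carry the $\ell_1$-metric on barycentric coordinates.

\section{Basic lemmas}\label{basic}

Let $\mathcal L$ be a finite set with a fixed-point-free involution $e\mapsto\overline e$. We call its elements \textit{literals} and the sets $\{e,\overline e\}$ \textit{pairs}. A \textit{clause} is a non-empty subset of $\mathcal L$ containing no pair. Two clauses \textit{clash} on a pair if they contain opposite members of it. A family of clauses defines a non-constant monotone function $f$ on the subsets $x$ of $\mathcal L$:
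\[
f(x)=1\quad\Longleftrightarrow\quad x\text{ meets every pair and every clause}.
\]
The literals $e$ and $\overline e$ are two independent variables. A clause is \textit{satisfied} once one of its literals has been found to be present. To \textit{open} a pair is to ask about both its members.

We \textit{win} as soon as some unasked literal is \textit{irrelevant}, meaning that $f$, restricted by the answers so far, does not depend on it. For instance, $\overline e$ is irrelevant if $e$ is present and all clauses containing $\overline e$ are satisfied. If both members of a pair are found to be absent, then $f=0$. In our strategies some literal is always still unasked at such a moment, so we usually pass over this possibility.

\begin{lemma}\label{copy}
Suppose that a family of clauses defines a non-evasive function. This remains true after either of the following operations:
\begin{description}
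\item[(i)] adding a new pair $\{e,\overline e\}$ and putting $e$ in every clause;
\item[(ii)] replacing the clauses by their preimages under a surjection $\mathcal L'\to\mathcal L$ that commutes with the involutions.
\end{description}
\end{lemma}
\begin{proof}
For (i), ask $e$. If it is present, then $\overline e$ is irrelevant. Otherwise ask $\overline e$ and follow the old strategy.

For (ii), it suffices to add a single copy $\{e',\overline{e'}\}$ of a pair $\{e,\overline e\}$. Follow the old strategy. If it stops without touching $\{e,\overline e\}$, then both restricted functions are zero. Otherwise we may assume that it asks $e$ first.

If $e$ is present, open the new pair. Either $\overline{e'}$ is present and $\overline e$ is irrelevant, or the old and new restricted functions agree. If $e$ is absent, ask $e'$. If $e'$ is present, then $\overline{e'}$ becomes irrelevant once $\overline e$ is asked. If $e'$ is absent, continue the old strategy with the conjunction of $\overline e$ and $\overline{e'}$ in place of $\overline e$.
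\end{proof}

Let $H\leq G$, and let $B\subsetneq B'$ be blocks of $H$ in one orbit, with no block strictly between them. The stabiliser of $B'$ induces a primitive group on the translates of $B$ inside $B'$. We call this group a \textit{component} of $H$. Put
\[
d=\lceil n^{2/3}\rceil,\qquad r=\lceil(\log_2n)^3\rceil.
\]
We call $H$ \textit{thin} if no component of degree $m\geq d$ contains $\Alt(m)$.

We use two results of Mar\'oti~\cite{Mar} on a primitive group of degree $m>24$. First, its order is less than $m^{1+\log_2m}$, unless it lies between $\Alt(s)^\ell$ and $\Sym(s)\wr\Sym(\ell)$ in the product action on $\ell$-tuples of $j$-subsets. Second, its order is less than $50m^{\sqrt m}$, unless it contains $\Alt(m)$.

\begin{lemma}\label{thin}
The following are equivalent for $H\leq G$:
\begin{description}
\item[(a)] $H$ is not thin;
\item[(b)] the stabiliser in $H$ of some $d$-set induces at least $\Alt(d)$ on it;
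\item[(c)] there is a $d$-set $D$ such that the stabiliser in $H$ of each $r$-subset of $D$ induces at least $\Alt(r)$ on that subset.
\end{description}
\end{lemma}
\begin{proof}
Assume (a), with blocks $B\subset B'$ and degree $m\geq d$, so that $|B|\leq n^{1/3}$. Let $M$ be a minimal subgroup of $H_{B'}$ inducing $\Alt(m)$. Then $M$ is perfect, and the kernel $M_0$ of this action lies in the Frattini subgroup, so it is nilpotent. Let $O\subseteq B'$ be an $M$-orbit. We claim that $|O\cap B|=1$, which gives (b).

Suppose not. As $M_B/M_0\cong\Alt(m-1)$ is simple of order greater than $|B|!$, the groups $M_B$ and $M_0$ induce the same group on $O\cap B$. This group is transitive and nilpotent, so it permutes some system of $p$ blocks regularly, with $p$ prime. Hence $M$ has an image $M'\leq C_p\wr\Alt(m)$ that meets the base group in a non-zero submodule $U$, and no proper subgroup of $M'$ maps onto $\Alt(m)$. If $U$ contains the vectors of sum zero, then $M'$ contains the top group $\Alt(m)$, a contradiction. Otherwise $U$ consists of the constant vectors. Then $M'$ is the double cover of $\Alt(m)$, and a point stabiliser splits it over $\Alt(m-1)$. This is impossible, because double transpositions lift to elements of order $4$.

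Clearly (b) implies (c). Assume (c). Then $D$ lies in one orbit, and all $2$-subsets of $D$ are $H$-equivalent. A maximal chain of block systems therefore yields blocks $B\subset B'$, as above, such that the points of $D$ lie in distinct translates of $B$ inside $B'$. The corresponding component has degree at least $d$ and order at least $r!/2>n^{1+\log_2n}$. So it is one of the product actions above. Its points are subsets of a set of size $s\ell$, and $d$ of them have constant pairwise intersection size. Fisher's inequality gives $d\leq s\ell$. If the component is not a natural alternating or symmetric group, then $\binom s2\leq n$ and $\ell\leq\log_2n$, whence $s\ell<d$. This proves (a).
\end{proof}

Let $H^*$ be the group of permutations preserving every $H$-orbit on sets of size at most $6$. We call $H$ \textit{closed} if $H=H^*$. The map $H\mapsto H^*$ is idempotent, preserves inclusions and commutes with conjugation.

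\begin{lemma}\label{closure}
If $H$ is thin, then so is $H^*$.
\end{lemma}
\begin{proof}
The two groups have the same orbits and blocks. Suppose that a component of $H^*$ contains $\Alt(m)$, with $m\geq d$ its degree. By choosing a point in each of six blocks, we see that the corresponding component of $H$ is $6$-homogeneous. It is then $6$-transitive by~\cite{LW}, and hence contains $\Alt(m)$ by the classification of multiply transitive groups~\cite{Cam}.
\end{proof}

\section{Some estimates for orbits on subsets}\label{estimates}

The first estimate is in the spirit of Babai and Pyber~\cite{BP}.

\begin{lemma}\label{room}
There is a constant $\varepsilon>0$ with the following property. Put $\eta=\exp(-n^\varepsilon)$. If $H$ is thin, then every $H$-orbit on $\Omega$ has size at most $\eta N$, and at most $\eta N$ sets $T\in\Omega$ satisfy $\overline T\in HT$.
\end{lemma}
\begin{proof}
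Let $T$ be a uniformly random subset of $\{1,\ldots,n\}$ and fix a set $T_0$. Since $N\geq2^n/(n+1)$, it suffices to show that the events $T\in HT_0$ and $\overline T\in HT$ have probability at most $\exp(-n^{\varepsilon'})$ for some constant $\varepsilon'>0$.

Each event prescribes $|T\cap O|$ for every orbit $O$, and a prescribed value has probability at most $1/2$. We may therefore assume that $H$ has at most $n^{0.01}$ orbits. Fix an orbit of size at least $n^{0.99}$ and a maximal chain of block systems on it.

Suppose that one of these systems has block size $b\in[n^{0.01},n^{0.9}]$. Put $J=\lfloor n^{0.001}\rfloor$, and cut $(b/2,b/2+\sqrt b]$ into equal intervals $I_1,\ldots,I_{2J}$. There are at least $n^{0.09}$ blocks $B$. The numbers $|T\cap B|$ are independent, and each lies in a given interval with probability $\Theta(1/J)$. For each block, reveal which set $I_{2i-1}\cup I_{2i}$ contains $|T\cap B|$, and reveal the exact value if there is none. Except with probability at most $\exp(-n^{0.08})$, all $J$ of these sets occur. In that case the numbers of blocks with $|T\cap B|\in I_{2i}$ are conditionally independent, and each takes any given value with probability bounded away from $1$. Both events prescribe these $J$ numbers. For the second event, they must equal the known numbers of blocks with $b-|T\cap B|\in I_{2i}$. The bound follows.

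Otherwise the chain jumps from block size less than $n^{0.01}$ to block size greater than $n^{0.9}$. This component has degree greater than $d$, so it has order at most $50n^{\sqrt n}$. Hence $H$ induces at most $\exp(n^{0.7})$ permutations on the blocks of the finer system, of which there are $u\geq n^{0.98}$. For each such permutation $h$, each of the two conditions
\[
|T\cap hB|=|T_0\cap B|\ \text{ for all }B,\qquad |T\cap hB|=|B|-|T\cap B|\ \text{ for all }B
\]
has probability at most $2^{-u/2}$. A union bound finishes the proof.
\end{proof}

We recall from~\cite{Got} that, if $j\leq\ell\leq m-j$, then a function on the $j$-subsets of an $m$-set is zero whenever its sum inside every $\ell$-subset is zero.

\begin{lemma}\label{detect}
Let $H$ be closed, let $g\notin H$ and let $a\neq b$ be points. Then at least $2^{-15}N$ sets $T\in\Omega$ satisfy $a\in T$, $b\notin T$ and $g^{-1}T\notin HT$.
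\end{lemma}
\begin{proof}
Choose $j\leq6$ minimal such that $g\mathcal O\neq\mathcal O$ for some $H$-orbit $\mathcal O$ of $j$-sets. Put $\varphi=1_{\mathcal O}-1_{g\mathcal O}$ and $p(T)=\sum_{S\subseteq T}\varphi(S)$. If $g^{-1}T\in HT$, then $p(T)=0$. By minimality, $\varphi$ sums to zero over the $j$-sets containing any given $(j-1)$-set. So $\varphi$ is non-zero on some set avoiding $b$.

Restrict $p$ to the sets $T$ with $a\in T$ and $b\notin T$. Then $p(T)$ is the sum, over the $j$-subsets $S$ of $T\setminus\{a\}$, of
\[
\varphi(S)+\frac1{k-j}\sum_{y\in S}\varphi\big((S\setminus\{y\})\cup\{a\}\big).
\]
If $p$ were zero, this expression would vanish for all $S$ avoiding $a$ and $b$, by~\cite{Got}. The first term is an integer and the second has absolute value less than $1$, so both would vanish. Applying~\cite{Got} again, $\varphi$ would vanish on all sets avoiding $b$. Hence $p\neq0$.

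Choose as many disjoint transpositions $\tau_1,\ldots,\tau_e$ fixing $a$ and $b$ as possible, subject to $p'=\prod_i(1-\tau_i)p\neq0$. Then $e\leq6$. The function $p'$ changes sign under each $\tau_i$ and, by maximality, is invariant under all permutations of the other $n-2-2e$ points. It is therefore non-zero on every $T$ moved by all the $\tau_i$. There are $(2^{-e-2}+o(1))N$ such sets, and each of their orbits under $\langle\tau_1,\ldots,\tau_e\rangle$ contains a set with $p\neq0$.
\end{proof}

\section{A contractible complex with closed stabilisers}

By a theorem of Oliver~\cite{Oli}, applied to the family of soluble subgroups, $A=\Alt(5)$ acts smoothly on a disc so that $A$ has no fixed point and the fixed set of every proper subgroup is a disc. By~\cite{Ill}, we obtain a finite simplicial $A$-complex $B$ with $B^A=\emptyset$ and with $B^J$ contractible for all $J<A$. We fix $B$ once and for all, and write $CB$ for its cone. Oliver's theorem also applies to $G$ directly, but we need bounds on the size.

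\begin{lemma}\label{model}
There is a simplicial $G$-complex $Y$ of small dimension and moderate size such that:
\begin{description}
\item[(i)] all point stabilisers are thin and closed;
\item[(ii)] every Sylow subgroup of $G$ fixes a point;
\item[(iii)] there is a contraction $Y\times[0,1]\to Y$ with moderate Lipschitz constant on $\sigma\times[0,1]$ for every simplex $\sigma$.
\end{description}
\end{lemma}
\begin{proof}
Let $\mathcal T$ be the set of $r$-tuples of distinct points, and let $A$ permute the first five entries. Let $E$ be the $G$-space of $A$-equivariant maps $z:\mathcal T\to CB$ such that every $d$-set contains a tuple $\tau$ with $z(\tau)\in B$.

For $H\leq G$, put $J_\tau=\{\alpha\in A\mid\alpha\tau\in H\tau\}$. The $H$-fixed equivariant maps $\mathcal T\to CB$ form the product of the spaces $(CB)^{J_\tau}$, over representatives $\tau$ of the $(H\times A)$-orbits. If $J_\tau=A$, this factor is just the apex. By Lemma~\ref{thin}, $H$ is thin exactly when every $d$-set contains a tuple with $J_\tau\neq A$. So $E^H$ is empty unless $H$ is thin. If $H$ is thin, then $E^H$ is contractible. Indeed, in all factors with $J_\tau\neq A$, we first apply a strong deformation retraction of $(CB)^{J_\tau}$ onto $B^{J_\tau}$, and then contract $B^{J_\tau}$. We choose these finitely many homotopies to be piecewise linear, and hence Lipschitz.

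Now $E$ is a subcomplex of a product of a small number of copies of $CB$. Triangulate it as the order complex of its cells. It has small dimension $D$ and moderate size, and simplex stabilisers fix their simplices pointwise. The simplicial metric and the product metric agree up to a small factor. To see this, regard a point of an order complex as a non-decreasing step function from $[0,1]$ to the poset, whose step lengths are the barycentric coordinates. Thus our contractions of the spaces $E^H$ have small Lipschitz constant.

Consequently, for thin $H$, a map into $E^H$ from the boundary of a simplex or prism, which is $\lambda$-Lipschitz on each face with $\lambda\geq1$, extends over the interior with Lipschitz constant a small multiple of $\lambda$. We simply apply the contraction on a radial collar.

We construct an equivariant homotopy $F:E\times[0,1]\to E$ with
\[
F(z,0)=z,\qquad F(z,1)\in E^{(G_z)^*},
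\]
by induction over the orbits of simplices $\sigma$. First extend over $\sigma\times\{1\}$ inside $E^{(G_\sigma)^*}$, using Lemma~\ref{closure}. Then extend over $\sigma\times[0,1]$ inside $E^{G_\sigma}$. The boundary values lie in these spaces because faces have larger stabilisers. There are at most $2D+2$ rounds, so the final Lipschitz constant is moderate.

Identify $z$ with $hz$ whenever $h\in(G_z)^*$. This is an equivalence relation, and it identifies simplices compatibly with their faces. The vertices of a simplex lie in distinct orbits, so the quotient is a regular cell complex. Let $Y$ be its barycentric subdivision. The image of $z$ has stabiliser $(G_z)^*$, which gives (i). Sylow subgroups are thin, which gives (ii).

Equivariant maps can only enlarge stabilisers, so $F$ descends to $Y$. Moreover, $F(\cdot,1)$ is constant on equivalence classes. Thus the identity of $Y$ is homotopic to a map that factors through $E$, and we continue with the contraction of $E$. The quotient map is simplicial on $\sd E$, so it has small Lipschitz constant. This gives (iii).
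\end{proof}

Write $L\sim L'$ if the simplicial complexes $L$ and $L'$ are connected by a moderate number of elementary collapses and expansions, through complexes of small dimension. No equivariance is required. We use three standard facts:
\begin{itemize}
\item deleting a face with collapsible link, together with the faces containing it, is a collapse;
\item a join with a collapsible factor is collapsible;
\item if $L$ collapses to $L'$, then $\sd L$ collapses to $\sd L'$.
\end{itemize}
The next proof is a quantitative form of Whitehead's mapping cylinder argument, with the cylinders for posets used in~\cite{BM}.

\begin{lemma}\label{simple}
There is a simplicial $G$-complex $L_0$ of small dimension and moderate size, with thin and closed face stabilisers, such that $L_0\sim\mathrm{point}$.
\end{lemma}
\begin{proof}
Let $Q$ be the poset of non-empty faces of $Y$, and put $Z=\Delta(Q)$. Subdivide $Y$ barycentrically a small number of times, and let $X$ be the resulting face poset. Each subdivision multiplies the mesh by at most $1-1/(\dim Y+1)$, so we can make the inverse of the mesh exceed any given moderate quantity, with $|X|$ moderate.

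Every point of $Y$ has a coordinate at least $1/(\dim Y+1)$. Hence simplicial approximation of the contraction, at moderately many times, gives a sequence of simplicial maps in which consecutive maps are contiguous. Insert their unions between them. We obtain a moderately long sequence of order-preserving maps $X\to Q$, in which consecutive maps are comparable, leading from the carrier map to a constant map.

For an order-preserving $\phi:X\to Q$, let $C(\phi)$ be the clique complex of the following graph on $X\sqcup Q\sqcup\{\infty\}$. Join comparable elements of $X$, join comparable elements of $Q$, join $x\in X$ to $y\in Q$ when $\phi(x)\leq y$, and join $\infty$ to all of $X$.

If $\phi$ is the carrier map, delete the elements of $Q$ in increasing order. Each link has an iterated barycentric subdivision of a simplex as a join factor, and what remains is a cone. So $C(\phi)$ is collapsible.

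If $\phi\leq\phi'$, then $C(\phi)$ collapses to $C(\phi')$. Indeed, changing values from the top of $X$ downwards, we may assume that the maps differ only at $x$. First delete the edges $xy$ with $y>\phi(x)$ and $y\not\geq\phi'(x)$; their links are cones with apex $\phi(x)$. Then delete the edge from $x$ to $\phi(x)$; its link is a cone with apex $\phi'(x)$.

If $\phi$ has constant value $y_0$, delete the edges $xy$ with $y>y_0$ in the same way. Add a vertex $y_1$ with link $\Delta(X)*y_0$, and then delete the edges $xy_0$, whose links are cones with apex $y_1$. The result is $Z\vee Z^-$, where $Z^-$ is the suspension of $\Delta(X)$ and $\vee$ denotes a disjoint union joined by one edge. Thus
\[
Z\vee Z^-\sim\mathrm{point}.
\]
An end of the joining edge can be slid along any edge by one expansion and one collapse. So, for connected complexes of moderate size, $\vee$ is well defined, associative and commutative up to $\sim$, and it respects $\sim$.

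By Lemma~\ref{model}(ii), the orbit lengths on the vertices of $Z$ have greatest common divisor $1$. So there are $G$-invariant functions $\alpha,\beta$ on the vertices, with moderate non-negative integer values, such that $\sum\beta(v)=1+\sum\alpha(v)$. Form $L_0$ by joining $\alpha(v)$ copies of $Z$ and $\beta(v)$ copies of $Z^-$ to each vertex $v$ of $Z$. We let $G$ permute these copies, with $G_v$ acting trivially on those at $v$. No new stabilisers occur, and $L_0$ consists of equally many copies of $Z$ and of $Z^-$.
\end{proof}

\section{A non-evasive function without symmetry}\label{cubical}

The \textit{spider} on a set $X$ is a tree with one centre and with legs of equal length indexed by $X$. Its \textit{cells} are its vertices and edges. The \textit{level} of a cell is the set of distances of its vertices from the centre. Every cell other than the centre has a \textit{branch} in $X$.

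Fix a sequence of complexes as in Lemma~\ref{simple}, and let $q$ be a small bound for the size of their faces. For $1\leq i\leq q$, let $X_i$ be the $G$-set consisting of the faces of $L_0$ of size $i$, together with one regular orbit for each other face of size $i$ that occurs in the sequence. We identify each such face with one point of its orbit. Put $m=100q^2$, and let $S_i$ be the spider on $X_i$ with legs of length $m$.

For a complex $L$ in the sequence, let $K(L)$ be the set of functions from the faces of $L$ to $[0,m]$ whose support is a chain and whose maximum is $m$. This is a cubical subcomplex of $S_1\times\cdots\times S_q$. It is the union of the boxes $[\sigma,\tau]$, for $\emptyset\neq\sigma\subseteq\tau\in\sd L$, consisting of the functions equal to $m$ on $\sigma$ and to $0$ outside $\tau$.

An elementary collapse $(\rho,\rho\cup\{v\})$ of $\sd L$ induces a collapse of the boxes. First remove $[\sigma,\rho]$ together with $[\sigma,\rho\cup\{v\}]$, for $\sigma\subseteq\rho$ in order of increasing size. Then fix $u\in\rho$, and remove $[\sigma\cup\{u\},\rho\cup\{v\}]$ together with $[\sigma,\rho\cup\{v\}]$, for $v\in\sigma$ and $u\notin\sigma$, again in order of increasing size. Each of these steps splits into elementary collapses of unit cubes.

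We thus have subcomplexes $K_0,\ldots,K_M$ of $S_1\times\cdots\times S_q$, with $M$ moderate, such that $K_0=K(L_0)$ is $G$-invariant and $K_M$ is a vertex. Consecutive complexes differ by one cell and one of its facets.

Let $S_0$ be the spider on $X_0=G$ with legs of length $M$. Define a $G$-invariant subcomplex $K$ of $S_0\times S_1\times\cdots\times S_q$ as follows. Over the vertex of level $t$ on leg $g$ place $gK_t$, and over the following edge place $g(K_t\cap K_{t+1})$. Then $K$ has moderate size. All stabilisers of branches are thin and closed, and every point of $K$ has level $m$ in one of $S_1,\ldots,S_q$.

Two cells of $K$ are \textit{compatible} if, in every spider, their levels intersect and their branches agree whenever both are defined.

\begin{lemma}\label{psi}
There are clauses $\psi(c)$, indexed by the cells of $K$, on a set $\mathcal L$ of literals of small size, such that:
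\begin{description}
\item[(i)] $\psi(c)$ and $\psi(c')$ clash exactly when $c$ and $c'$ are incompatible;
\item[(ii)] some literal lies in all the clauses;
\item[(iii)] the clauses define a non-evasive function.
\end{description}
\end{lemma}
\begin{proof}
By Lemma~\ref{copy}(i) we may ignore (ii). In each spider, encode the branch by a binary name and the level by the reflected Gray code, which embeds a path in the graph of a cube. In $S_0$ we use signed levels, positive on leg $1$ and negative on the other legs, and we let the last word of the Gray code represent $M$.

The number of bits is small. For each bit $\beta$, take a pair of literals $(\beta,0)$ and $(\beta,1)$. A cell \textit{fixes} the Gray bits that are constant on it and the bits of the names of its branches. Let $\psi(c)$ consist of the literals $(\beta,1-\epsilon)$ such that $c$ fixes $\beta$ at the value $\epsilon$. Then (i) holds.

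An input $x$ meeting every pair assigns to each bit the non-empty set of its present values. Say that $x$ \textit{describes} a cell of a spider if the product of these sets over the Gray bits is exactly the code of its level and, unless the cell is the centre, the product over the name bits is exactly the name of its branch. The input misses $\psi(c)$ precisely when it describes a face of $c$ in every spider. Hence $f(x)=0$ precisely when $x$ describes a cell of $K$.

To \textit{test} a name, we ask the literals contradicting it one at a time. After each absent literal we ask its opposite, and we stop at the first present literal.

\smallskip
\textit{Step 1.} Treat the Gray bits of $S_0$ from the most significant downwards, keeping an interval of the path that is initially the whole path. The next bit $\beta$ takes a value $\epsilon$ on the first half of the interval and the other value on the second half. Ask $(\beta,\epsilon)$. If it is present, pass to the first half and leave its opposite unasked. If it is absent, ask its opposite and pass to the second half. We end at a single signed level $h$.

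Suppose that $h=M$. As $K_M$ is a vertex, all unsatisfied clauses have the same unasked literals. Ask these one at a time. If one is present, its opposite is irrelevant; if none is, then $f=0$. In both cases we win.

So assume that $h<M$. The last literal $p$ left unasked corresponds to the edge from $h$ to $h+1$. Ask the other literals left unasked. Each of them corresponds to an edge of the cube leading from $h$ to a level beyond $h+1$. So if one of them is present, no cell can be described, and $p$ is irrelevant. Assume that all are absent.

\smallskip
\textit{Step 2.} If $h<0$, open the name pairs of $S_0$. Then $p$ is irrelevant unless $h\geq-M$ and the answers spell the name of some $g\neq1$. If $h\geq0$, test the name of $g=1$. If a contradicting literal is present, then only the centre of $S_0$ can be described, and the opposite literal is irrelevant.

In the remaining cases put $t=|h|$ and $t'=|h+1|$. The value of $p$ now selects whether the input is tested against $gK_t$ or against $g(K_t\cap K_{t'})$. If these are equal, then $p$ is irrelevant. Otherwise their difference consists of a cell $c'$ and a facet $c$ of it.

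\smallskip
\textit{Step 3.} The cells $c$ and $c'$ differ in just one spider, where they are a vertex and an edge. Test the name of the branch of this edge. If a contradicting literal is present, let $p'$ be its opposite. Otherwise let $p'$ be the Gray literal that distinguishes the edge from the vertex. Ask all literals except $p$ and $p'$. Whether the input describes a member of $\{c,c'\}$ does not depend on $p'$. If it does describe one, then $f$ equals the value of $p$, and $p'$ is irrelevant. If it does not, then $p$ is irrelevant.
\end{proof}

\section{Equivariant clauses}

Let $\Lambda$ be the graph on $G\times\{1,2,3,4\}$ in which the vertices $(g,1)$ form a clique and each sequence $(g,1),(g,2),(g,3),(g,4)$ is a path. We regard every vertex as adjacent to itself. Let $W$ be the graph on the triples $(c,g,\ell)$, with $c$ a cell of $K$ and $(g,\ell)\in\Lambda$. Two triples are adjacent if their cells are compatible and their vertices of $\Lambda$ are adjacent. The group $G$ acts on the first two entries.

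\begin{lemma}\label{theta}
There are $\delta>0$ with $1/\delta$ small, and clauses $\Theta(w)\subseteq\Omega$ for $w\in W$, with $\Theta(gw)=g\Theta(w)$, such that:
\begin{description}
\item[(i)] clauses of adjacent vertices do not clash;
\item[(ii)] for all points $a\neq b$, clauses of non-adjacent vertices clash on at least $\delta N$ pairs that separate $a$ and $b$;
\item[(iii)] $\Theta(c,1,4)=\kappa^{-1}(\psi(c))$ for a map $\kappa:\Omega\to\mathcal L$ that commutes with the involutions and has all fibres of size at least $\delta N$.
\end{description}
\end{lemma}
\begin{proof}
Put $X=X_0\sqcup\cdots\sqcup X_q$. Encode the unsigned levels in all spiders by Gray codes with values $\pm1$, and add one constant bit equal to $1$. For such a bit $\beta$, let $\beta(c)$ be its value on the cell $c$ if it is constant there, and $0$ otherwise. These functions are $G$-invariant. A \textit{role} is one of these bits or one of the indices $0,\ldots,q$. The number $R$ of roles is small.

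For each $G$-orbit of elements $(v,P)\in X\times\mathcal P$, make three independent uniform choices:
\begin{itemize}
\item a real number $\pi(v,P)\in[0,m)$;
\item a role;
\item $G$-invariant signs $s(v,T)=-s(v,\overline T)\in\{\pm1\}$, where $P=\{T,\overline T\}$.
\end{itemize}
The last choice is impossible when $\overline T\in G_vT$, and then we put $s(v,T)=0$. By Lemma~\ref{room}, this affects at most $\eta N$ pairs for each $v$.

For a point $z\in K$, let $z_v$ be its level on the leg $v$, taken to be $0$ if $z$ is not on that leg. Say that $v\in X\setminus X_0$ \textit{governs} $P$ on a cell $c$ if, for every $z\in c$, it is the unique maximiser of $z_v+\pi(v,P)$ in $X\setminus X_0$. Since some level equals $m$, only the branches of $c$ compete. There are at most $q$ of them and they lie in distinct orbits. A governor exists if their scores at one vertex of $c$ differ pairwise by more than $2$. This has probability at least $1-2q^2/m=0.98$.

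Define $\Phi(c)\subseteq\Omega$ as follows. We put $T\in P$ in $\Phi(c)$ if $P$ has a governor $v$ on $c$ and one of the following holds:
\begin{itemize}
\item the role of $(v,P)$ is a bit $\beta$, and $s(v,T)\beta(c)=1$;
\item the role of $(v,P)$ is an index $i$, the cell $c$ has a branch $u$ in $S_i$, and $s(u,T)=1$.
\end{itemize}
The map $\Phi$ is equivariant. Compatible cells share a point, so their governors agree when both exist. It follows that their images under $\Phi$ do not clash.

Let $c$ and $c'$ be incompatible and fix $a\neq b$. We claim that, for at least $2^{-16}N$ pairs separating $a$ and $b$, the sets $\Phi(c)$ and $\Phi(c')$ clash with probability at least $1/(4R^2)$. Discard the $o(N)$ pairs on which a branch of either cell has sign $0$.

Suppose first that the cells have distinct branches $u,u'$ in $S_i$. By Lemma~\ref{detect}, there are enough sets $T$ for which $(u,T)$ and $(u',T)$ lie in different orbits. For these, the two signs are opposite with probability at least $1/2$. There is then a clash if both governors exist and have role $i$. Otherwise the cells have disjoint levels in some spider, so $\beta(c)=-\beta(c')\neq0$ for some bit $\beta$. If the two governors give $T$ the same sign, there is a clash when both have role $\beta$. If they give opposite signs, there is a clash when both have the constant bit as role. This proves the claim. The constant bit also shows that $\Phi(c)$ meets any undiscarded pair with probability at least $1/(2R)$.

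Next choose, independently for each $P\in\mathcal P$, a uniform $\theta(P)\in\{1,2,3\}$ and a uniform bijection from $P$ to a pair of $\mathcal L$. These bijections define $\kappa$. On the pair $P$, let $\Theta(c,1,\ell)$ agree with
\[
\Phi(c)\ \text{ if }\theta(P)>\ell,\qquad\emptyset\ \text{ if }\theta(P)=\ell,\qquad\kappa^{-1}(\psi(c))\ \text{ if }\theta(P)<\ell.
\]
Extend $\Theta$ equivariantly. Then (i) holds, by the above and Lemma~\ref{psi}(i).

Let $(c,g,\ell)$ and $(c',g',\ell')$ be non-adjacent, with $\ell\leq\ell'$. We show that the expected number of clashes on pairs separating $a$ and $b$ is at least $N$ divided by a small quantity.

Suppose that $(g,\ell)$ and $(g',\ell')$ are adjacent, so that the cells are incompatible. If $\ell=1$, both clauses use $\Phi$ on $P$ when $\theta(g^{-1}P)=\theta(g'^{-1}P)=3$, and the claim applies. If $\ell\geq2$, then $g=g'$, both clauses use $\psi$ when $\theta(g^{-1}P)=1$, and Lemma~\ref{psi}(i) applies.

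Suppose that $g=g'$ and $\ell'\geq\ell+2$. When $\theta(g^{-1}P)=\ell+1$, the first clause uses $\Phi$ and the second uses $\psi$. By Lemma~\ref{psi}(ii), the second then contains a prescribed member of $P$ with probability at least $1/|\mathcal L|$.

Finally, suppose that $g\neq g'$ and $\ell'\geq2$. A proportion bounded away from zero of all pairs separate $a$ and $b$ and satisfy $g^{-1}P\neq g'^{-1}P$. Indeed, it suffices that $P$ also separates some fixed point from its distinct image under $gg'^{-1}$, apart from the at most $2^{n/2}$ sets that this permutation sends to their complements. On such a pair the two clauses are independent. The first meets $P$, and the second contains the opposite literal, each with probability whose inverse is small.

So we can choose $\delta\leq1/(2|\mathcal L|)$, with $1/\delta$ small, such that all these expectations are at least $2\delta N$. A clash on a given pair depends on at most $2q+4$ of our independent choices, counting one choice per orbit and one per pair. By Lemma~\ref{room}, each choice affects at most $(2q+4)\eta N$ pairs. The bounded differences inequality~\cite{McD} shows that a given instance of (ii) fails with probability at most
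\[
\exp\left(-\frac{\delta^2}{(2q+4)^2\eta}\right).
\]
There are moderately many instances, and $1/\eta$ outgrows every small quantity. So (ii) holds with probability tending to $1$, and so does (iii), by Chernoff's bound. Every vertex of $W$ has a non-neighbour, so (ii) also shows that the sets $\Theta(w)$ are non-empty.
\end{proof}

\section{Breaking the symmetry}

A permutation moving $s$ points has at most $n-s/2$ cycles. It therefore fixes at most $2^{n-s/2}$ subsets (as in~\cite[Lemma~4.2]{Spi}), and it sends at most that many subsets to their complements. So there is $s=(\log n)^{O(1)}$ such that every permutation moving more than $s$ points fixes at most $\delta N/4$ pairs. We call these permutations \textit{long} and the others \textit{short}. The number of short permutations is small. A short permutation sending $a$ to $b\neq a$ moves every pair that separates $a$ and $b$.

\begin{lemma}\label{batches}
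There are sets $C_0,\ldots,C_7\subseteq\Omega$ of small size, whose members lie in distinct pairs, with the following property. Let $C$ be the set of all these pairs. Let $w,w'\in W$ be non-adjacent, and let $g,g'\neq1$ be permutations, at least one of them long. Then every $C_j$ contains a set $T$ with
\[
T\in\Theta(w),\qquad\overline T\in\Theta(w'),\qquad\{T,\overline T\}\notin gC\cup g'C.
\]
\end{lemma}
\begin{proof}
Form each $C_j$ from $t$ independent uniform samples of $\Omega$, where $t$ is small. With probability tending to $1$, the $8t$ pairs are distinct.

Fix $w,w',g,g'$ and $j$. By Lemma~\ref{theta}(ii), at least $\delta N/2$ sets $T$ satisfy the first two conditions and lie in a pair moved by both $g$ and $g'$. Except with probability $\exp(-\delta t/16)$, at least $\delta t/4$ of the samples in $C_j$ are of this kind.

Call a sample a \textit{coincidence} if its pair is the image of an earlier pair under $g^{\pm1}$ or $g'^{\pm1}$. Given the earlier samples, this has probability at most $64t/N$. So the probability of at least $u=\lceil\delta t/20\rceil$ coincidences is at most $(512t^2/N)^u\leq2^{-u}$. Each coincidence accounts for at most four relations $P=gP'$ or $P=g'P'$ between distinct pairs of $C$. Hence fewer than $u$ coincidences spoil fewer than $\delta t/4$ samples.

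There are moderately many choices of $w,w',g,g',j$. So a union bound succeeds for a suitable small $t$.
\end{proof}

We dismantle $\Lambda$ in seven rounds. In the first four rounds, delete the vertices $(g,4)$, $(g,3)$, $(g,2)$, $(g,1)$ with $g\neq1$, in this order. In the last three, delete $(1,1)$, $(1,2)$, $(1,3)$. The \textit{rank} of $(c,g,\ell)\in W$ is the round in which $(g,\ell)$ is deleted, and the rank of $(c,1,4)$ is $8$. Every vertex $w$ of rank $j\leq7$ is \textit{dominated} by a vertex $w^+$ of larger rank: every neighbour of $w$ of rank at least $j$ is adjacent to $w^+$.

For $w$ of rank $j$, let $\Gamma(w)$ be obtained from $\Theta(w)$ by deleting both members of every pair that meets $C_0\cup\cdots\cup C_{j-1}$. Our family consists of all the clauses
\[
g\Gamma(w)\qquad(g\in G,\ w\in W).
\]
We say that $g\Gamma(w)$ has \textit{vertex} $gw$ and \textit{frame} $g$. It is contained in $\Theta(gw)$ and agrees with it outside $gC$. In particular, it is non-empty.

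\begin{theorem}\label{strategy}
The function $f$ defined by these clauses is not evasive.
\end{theorem}
\begin{proof}
In stages $j=0,\ldots,7$, ask the members $T$ of $C_j$ one at a time. After each absent $T$, ask $\overline T$. Interrupt this process as soon as some $T$ is present.

Apply Lemma~\ref{batches}, recalling that every vertex has a non-neighbour. It shows that completing stage $0$ satisfies all clauses of frame different from $1$. It also shows that completing stage $j\geq1$ satisfies $\Gamma(w)$ for all $w$ of rank $j$. So if all stages are completed, the clauses that remain are the sets $\kappa^{-1}(\psi(c))$, restricted to the pairs outside $C$. The restriction of $\kappa$ to these pairs is still surjective, and we win by Lemmas~\ref{psi} and~\ref{copy}(ii).

Suppose instead that some $T_0\in C_j$ is present. We never ask $\overline{T_0}$, and we open the remaining pairs meeting $C_j$. A \textit{threat} is an unsatisfied clause containing $\overline{T_0}$. If at any time there is no threat, then $\overline{T_0}$ is irrelevant and we win.

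If $j=0$, every threat has frame different from $1$, and we define the \textit{guard} of a threat with vertex $w$ to be $\Gamma(w)$. If $j\geq1$, every threat has the form $\Gamma(w)$ with $w$ of rank $j$, and its guard is $\Gamma(w^+)$. The guards avoid all the pairs touched so far. We first arrange the following.

\smallskip
$(*)$ \textit{The vertices of the threats and of their guards are pairwise adjacent, and these guards are unsatisfied.}
\smallskip

If $j\geq1$, two threats with non-adjacent vertices would clash on a pair meeting $C_j$, by Lemma~\ref{batches}. One of them would then be satisfied. So the vertices of the threats are pairwise adjacent, and domination gives $(*)$.

Let $j=0$. The same argument shows that the vertex of a threat with long frame is adjacent to the vertex of every threat. Let $U$ be the union of the sets $gC$ with $g$ short, so that $C\subseteq U$ and $|U|$ is small. Open every pair outside $U$ on which $\Theta(w)$ and $\Theta(w')$ clash, where $w$ and $w'$ range over the vertices of the current threats.

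By Lemma~\ref{theta}(i), these pairs avoid the guards of the threats with long frame. A threat with short frame agrees with its guard on these pairs. So every surviving threat still has an unsatisfied guard. Since $|U|<\delta N$, any two threats with short frames and non-adjacent vertices clash on an opened pair, and they cannot both survive. Thus $(*)$ holds.

\smallskip
By $(*)$, the union of the guards contains no pair. Ask all its unasked literals, and ask the opposites of those that are absent. Then open all the pairs that are still untouched. The only unasked literals are now $\overline{T_0}$ and the opposites of the present literals of the guards. By $(*)$, no threat contains any of the latter.

If some guard is unsatisfied, then $f=0$ and we win. We may therefore assume that there is still a threat, with vertex $w$ say, and that its guard contains a present literal $T$. Then $\overline T$ is unasked, and we claim that it is irrelevant.

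Suppose that an unsatisfied clause with vertex $u$ contains $\overline T$. Then $u$ is not adjacent to the vertex of the guard. It follows that $u$ is not adjacent to $w$. This is immediate for $j=0$, and for $j\geq1$ it follows from domination, since $u$ has rank at least $j$. By Lemma~\ref{theta}(ii), this clause clashes with the threat on at least $\delta N-2|C|>1$ pairs. However, every literal of the threat other than $\overline{T_0}$ has been found absent, and its opposite has been found present. So the clause is satisfied, a contradiction.
\end{proof}

\section{Concluding remarks}

\begin{proof}[Proof of Theorem~$\ref{main}$]
Say that a $k$-uniform hypergraph on $2k$ vertices has the property if its edge set meets every complementary pair and every clause $g\Gamma(w)$. This condition is monotone and invariant under $\Sym(2k)$. The complete hypergraph satisfies it and the empty hypergraph does not. By Theorem~\ref{strategy}, it is not evasive.
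\end{proof}

The hypothesis $n=2k$ provides an invariant pairing of the possible edges. This is what allows a single positive answer to make another question unnecessary. For $n>2k$ the action of $\Sym(n)$ on $k$-sets is primitive, and some substitute for this pairing would be needed.

\end{document}
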